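\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Qm}{[Q]}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\nn}{\mathbf n}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{Failure of weak compactness\\
for wave maps and harmonic maps:\\
characteristic phases, point sources and weak limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

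\begin{document}
\maketitle

\begin{abstract}
We construct sequences of wave maps of bounded energy into closed Riemannian
manifolds whose weak limits are not wave maps. Such sequences exist in every
space dimension $d\ge3$; for $d=2$ they are excluded by the compactness theorem
of Freire, M\"uller and Struwe. For $d\ge4$ the maps are smooth, and the target
may be a sphere with a real-analytic metric arbitrarily close to the round one,
or a manifold of negative curvature. These maps are obtained by letting two
rotation angles of the target depend on two nearly characteristic phases. For
$d=3$ the maps are static and have finitely many point singularities. They show
also that a weak $H^1$ limit of weakly harmonic maps need not be weakly harmonic,
and that the energy of a weakly harmonic map does not bound its second
derivatives in $L^1$. The case of smooth wave maps with $d=3$ remains open.
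\end{abstract}

\section{Introduction}
\subsection{The question and the method}
We study wave maps from a flat torus into a closed Riemannian manifold $(N,g)$,
\begin{equation}\label{eq:main}
  D^\alpha\partial_\alpha u=0,\qquad u:\R\times\T^d\to N,\qquad
  E(u)=\frac12\int_{\T^d}\bigl(|\partial_tu|^2+|\nabla u|^2\bigr)\,dx .
\end{equation}
The time-independent solutions are the harmonic maps. An energy bound gives only
weak convergence of the first derivatives, and \eqref{eq:main} is quadratic in
them. The weak compactness problem asks whether the equation nevertheless passes
to the limit:
\begin{quote}
\emph{Is every weak limit of wave maps of uniformly bounded energy a weak wave map?}
\end{quote}
The answer is yes for homogeneous targets, and for all targets when $d=2$. To our
knowledge the question has been open for general targets when $d\ge3$, already
for time-independent weak solutions. We show that the answer is no.

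We use two devices. The first, from Kaptsov's work on exact solutions of $\Box u=F(u)$
\cite{Kap}, is that a parameter of a solution can be made to depend on
a characteristic phase $\theta$, because the term containing
$\partial\theta\cdot\partial\theta$ disappears \cite[\S2.1]{Kap}. We apply this to
two rotation angles of the target and two phases travelling in opposite
directions. As the phases approach characteristic ones, the mixed term
$\partial\theta_1\cdot\partial\theta_2$ dominates. It multiplies an off-diagonal
coefficient of the target metric, so an arbitrarily small coefficient of the right
sign produces an attractive potential and binds the wave into lumps.

The second device is the field of a point source with a prescribed position and
an arbitrary angular pattern (compare the Liouville fields in \cite[\S8.5]{Kap}). Such a source need not be in
equilibrium. We use four of them to hold a static lump open against the forces
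that would make it collapse.

In both cases the lump has a Coulomb tail in one direction of the target. The
energy and the charge of a lump are both proportional to its size. An array of many
small lumps therefore has bounded energy and a total charge that does not tend
to zero, and this charge survives as a source in the limit equation.

\subsection{Main results}
\begin{enumerate}
\item \emph{Weak compactness fails in every dimension $d\ge3$.} Every closed
  manifold of dimension at least $8$ has a smooth metric for which some sequence
  of weak wave maps of bounded energy converges weakly to a map that is not a weak
  wave map. The members of the sequence conserve energy locally
  (Theorem~\ref{thm:weak}).
\item \emph{It fails for harmonic maps.} The same sequence consists of weakly
  harmonic maps on $\T^3$, each smooth outside a finite set. Its weak limit is
  Lipschitz and is not weakly harmonic (Theorem~\ref{thm:weak}). The second
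  derivatives are unbounded in $L^1$ (Corollary~\ref{cor:W21}).
\item \emph{For $d\ge4$ it fails for smooth solutions.} There are globally smooth
  wave maps of arbitrarily small energy, with values in an arbitrarily small
  ball, whose weak limit runs at constant speed along a circle that is not a geodesic
  (Theorem~\ref{thm:smooth}).
\item \emph{The smooth examples occur next to space forms.} The target in item~3 may
  be $S^m$, $m\ge6$, with a real-analytic metric arbitrarily close to the round
  metric, for which weak compactness holds. It may also be a closed manifold of
  negative curvature (Corollary~\ref{cor:targets}).
\end{enumerate}

\subsection{Relation to previous work}
For spheres and other compact homogeneous targets \eqref{eq:main} can be written as
a system of conservation laws, which pass to weak limits in every dimension
\cite{Sh,Fr,TW}. For general targets and $d=2$, weak compactness was proved by
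Freire, M\"uller and Struwe \cite{FMS1,FMS2}, and it underlies the construction of
global weak solutions in \cite{MS}; see \cite{ShS} and, for a recent account,
\cite{GW}. For harmonic maps it is known on surfaces \cite{Be1,FMS2} and, in all
dimensions, for stationary maps \cite{Be2,Lin}. An $L^1$ bound on the second
derivatives of a weakly harmonic map in terms of its energy was conjectured by
Rivi\`ere \cite{Ri07}.

Point singularities that are not in equilibrium appear in \cite{BCL}. They are
behind the everywhere discontinuous harmonic maps of \cite{Ri95} and the
non-uniqueness of weak wave maps in \cite{Wi}. The recent result closest to our
static lump is Ziener's nonconstant weakly harmonic map from a three-dimensional
ball to $S^2$ with constant trace \cite{Zi}. The targets in these works are round
spheres, so no loss of compactness can occur there.

Several further ideas are borrowed. An array of small obstacles of critical
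capacity produces an extra term in the limit, as shown by Cioranescu and Murat
\cite{CM}. Twisting by a Killing field produces a potential \cite{SS}, and our smooth
lumps are relatives of Coleman's Q-balls \cite{Co}. The strategy of choosing a
conserved stress tensor first and building the equation around it is taken from
Tao \cite{Tao}. What we add are two kinds of charged lumps for the wave map
equation itself, and exact solutions containing arrays of them.

\subsection{Conventions and terminology}
The signature is $(+,-,\dots,-)$. We write $\nabla$ for the spatial gradient and
$\partial\theta\cdot\partial\theta'=\theta_t\theta'_t-\nabla\theta\cdot\nabla\theta'$.
The period of $\T^d$ can be changed by scaling. For $1$-forms,
$(\alpha\odot\beta)(v,v)=\alpha(v)\beta(v)$. The Euclidean metric is $g_E$, and
$B_r$ is the open ball of radius $r$ about the origin. We regard $N$ as
isometrically embedded in a Euclidean space.
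\begin{itemize}
\item A map with $\partial u\in L^\infty_tL^2_x$ is a \emph{weak wave map} if
  $\int\langle\partial^\alpha u,\partial_\alpha\psi\rangle=0$ for every bounded,
  compactly supported $H^1$ field $\psi$ tangent to $N$ along $u$. \emph{Weakly
  harmonic} maps are defined in the same way without the time variable.
\item \emph{Weak convergence} means that $u_j\to u$ in $L^2_{\rm loc}$ and
  $\partial u_j\to\partial u$ weakly-$*$ in $L^\infty_tL^2_x$. Under an energy bound it
  follows from local convergence in measure.
\item The \emph{tension} of a smooth map is the trace of its second fundamental form.
  It vanishes exactly for wave maps or, on a Euclidean domain, for harmonic maps.
\end{itemize}
A solution in dimension $d$ is also a solution in every higher dimension,
independent of the additional variables. It therefore suffices to treat $d=4$ for
smooth maps and $d=3$ for weak ones. The marker \Qm\ indicates a result quoted from
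the literature.

\section{Parameters depending on two phases}\label{sec:phases}
Let $m\ge6$ and $K\in\{1,0,-1\}$. We use coordinates
$Z=(z_0,z_1,z_2,Z')\in\C^3\times\R^{m-6}$ with $|Z|<\frac12$, in which the metric of
constant curvature $K$ is
\[
  g_K=|dZ|^2+K\,\frac{(Z\cdot dZ)^2}{1-K|Z|^2}.
\]
For $0<\delta<1$ put
\begin{equation}\label{eq:metric}
  g=g_K-2\delta\,f\,\alpha_1\odot\alpha_2,\qquad
  f=1-|Z|^2,\qquad \alpha_j=\operatorname{Im}(\bar z_j\,dz_j).
\end{equation}
This form is positive definite, since $g_K\ge\frac45|dZ|^2$ and
$|2\alpha_1\odot\alpha_2|\le\frac14|dZ|^2$. The rotations
\[
  \mathcal R(\theta_0,\theta_1,\theta_2)Z=(e^{i\theta_0}z_0,e^{i\theta_1}z_1,e^{i\theta_2}z_2,Z')
\]
are isometries of $g$. Their generators $J_0,J_1,J_2$ satisfy
\begin{equation}\label{eq:gram}
  g(J_j,J_j)=|z_j|^2,\qquad g(J_0,J_1)=g(J_0,J_2)=0,\qquad
  g(J_1,J_2)=-\delta f\,|z_1|^2|z_2|^2 .
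\end{equation}

Let $\sn r$ be $\sin r$, $r$ or $\sinh r$ for $K=1,0,-1$, and let $\cs=\sn'$, so
that $\cs'=-K\sn$. On the surface $\Sigma=\{z_0\in\R,\ z_1=z_2\in\R,\ Z'=0\}$ we
introduce coordinates $(w,\varphi)$ by
\[
  z_0=\cs\varphi\,\sn w,\qquad z_1=z_2=\frac{\sn\varphi}{\sqrt2}.
\]
The fields $J_j$ are orthogonal to $\Sigma$, and on $\Sigma$
\[
  g=d\varphi^2+\cs^2\varphi\,dw^2,\qquad f=1-\cs^2\varphi\,\sn^2w-\sn^2\varphi .
\]
Write the points of $\R^{1+4}$ as $(t,X,y)$ with $X\in\R^3$, $y\in\R$. For
$\Omega>0$, $\kappa>1$ and $\nu=\sqrt{\kappa^2-1}$ we take the phases
\begin{equation}\label{eq:phases}
  \theta_0=\Omega t,\qquad\theta_1=\kappa y+\nu t,\qquad\theta_2=\kappa y-\nu t .
\end{equation}
The last two travel with speed $\nu/\kappa$, which tends to $1$ as
$\kappa\to\infty$, and
\begin{equation}\label{eq:products}
  \partial\theta_1\cdot\partial\theta_1=\partial\theta_2\cdot\partial\theta_2=-1,\qquad
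  \partial\theta_1\cdot\partial\theta_2=-(2\kappa^2-1).
\end{equation}

\begin{lemma}[reduction by two phases]\label{lem:reduction}
Let $v=(w,\varphi):\R^3\to\Sigma$ be smooth, let $b=\delta(2\kappa^2-1)$, and put
\begin{equation}\label{eq:potential}
  \mathcal U=\tfrac12\sn^2\varphi-\tfrac b4\,f\,\sn^4\varphi-\tfrac12\Omega^2\cs^2\varphi\,\sn^2w .
\end{equation}
Then $u=\mathcal R(\theta_0,\theta_1,\theta_2)\,v(X)$ is a wave map for $g$ if
\begin{align}
  \Delta\varphi&=\mathcal U_\varphi-K\sn\varphi\,\cs\varphi\,|\nabla w|^2,\label{eq:phi}\\
  \Delta w&=2K\,\frac{\sn\varphi}{\cs\varphi}\,\nabla\varphi\cdot\nabla w
     +\sn w\,\cs w\,\bigl(\tfrac b2\sn^4\varphi-\Omega^2\bigr).\label{eq:w}
\end{align}
\end{lemma}
\begin{proof}
Let $\tau=D^\alpha\partial_\alpha u$. Translations in $t$ and $y$ act on $u$ by
isometries, so it suffices to prove $\tau=0$ at $t=y=0$. The maps
\[
  \sigma_1Z=(\bar z_0,z_2,z_1,Z'),\qquad \sigma_2Z=(z_0,\bar z_2,\bar z_1,-Z')
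\]
are isometries of $g$ with common fixed set $\Sigma$, and
$u(-t,X,y)=\sigma_1u(t,X,y)$, $u(t,X,-y)=\sigma_2u(t,X,y)$. Hence $\tau(0,X,0)$ is
fixed by $d\sigma_1$ and $d\sigma_2$, that is, it is tangent to $\Sigma$.

By \eqref{eq:gram} and \eqref{eq:products}, for any $v$ the Lagrangian density of $u$ is
\[
  \mathcal L=-\tfrac12g(\partial^\alpha u,\partial_\alpha u)
  =\tfrac12|\nabla v|^2-\tfrac12\sum_{j,l}g(J_j,J_l)\,\partial\theta_j\cdot\partial\theta_l
  =\tfrac12|\nabla v|^2+\mathcal U(v).
\]
Vary $v$ inside $\Sigma$ with compact support in $X$, and let $\dot u$ be the resulting
variation of $u$. Then
$\dot{\mathcal L}=g(\tau,\dot u)-\partial_\alpha\,g(\partial^\alpha u,\dot u)$, and all
scalar products here are independent of $t$ and $y$. Integration in $X$ gives
$\int g(\tau,\dot u)\,dX=\int\dot{\mathcal L}\,dX$. The right side vanishes, because
\eqref{eq:phi}--\eqref{eq:w} are the Euler--Lagrange equations of
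$\int(\frac12|\nabla v|^2+\mathcal U)\,dX$. Thus $\tau(0,X,0)$ is also normal to $\Sigma$.
\end{proof}

The quartic term of \eqref{eq:potential} comes only from the mixed product of the
phases. However small $\delta$ is, its coefficient $b$ can be made as large as we
wish by taking the phases close to characteristic ones.

\section{Two phases: smooth wave maps in four space dimensions}\label{sec:smooth}
\subsection{A periodic array of lumps}
Let $Q$ be the positive radial decaying solution of $-\Delta Q+Q=Q^3$ on $\R^3$. It
decays exponentially together with its derivatives, and the kernel of
$-\Delta+1-3Q^2$ in $H^2(\R^3)$ is spanned by the three derivatives $\partial_jQ$
\cite{We,Kw}. \Qm

Let $\T_L=(\R/L\Z)^3$ with $L\ge1$. A function is called even if it is invariant under
$X\mapsto-X$. Fix an even cutoff $\chi\in C_c^\infty(B_{1/2})$ equal to $1$ near the
origin, and regard $Q_L=\chi(X/L)\,Q$ as a function on $\T_L$. Then
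\begin{equation}\label{eq:residual}
  \|\Delta Q_L-Q_L+Q_L^3\|_{L^2}\to0\qquad(L\to\infty).
\end{equation}

\begin{lemma}[estimates uniform in the period]\label{lem:linear}
There is a constant $C$ such that the following holds for all large $L$.
\begin{enumerate}
\item The operator $A_L=-\Delta+1-3Q_L^2$ is an isomorphism from the even functions in
  $H^2(\T_L)$ to those in $L^2(\T_L)$, and $\|A_L^{-1}\|\le C$.
\item If $\eta\in H^2(\T_L)$ has mean zero, then
  \[
    \|\eta\|_{L^6}+\|\eta\|_{L^\infty}\le C\|\nabla\eta\|_{H^1},\qquad
    \|\nabla\eta\|_{H^1}\le C\bigl(\|\Delta\eta\|_{L^1}+\|\Delta\eta\|_{L^2}\bigr).
  \]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Since $A_L$ is self-adjoint with compact resolvent, it suffices to prove
$\|\phi\|_{H^2}\le C\|A_L\phi\|_{L^2}$ for even $\phi$. Otherwise there are
$L\to\infty$ and even $\phi_L$ with $\|\phi_L\|_{H^2}=1$ and $A_L\phi_L\to0$ in
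$L^2$. A subsequence converges in $L^2_{\rm loc}(\R^3)$ to an even element of the kernel of
$-\Delta+1-3Q^2$ in $H^2(\R^3)$. This element is zero, the $\partial_jQ$ being odd.
Since $Q$ decays, $Q_L^2\phi_L\to0$ in $L^2$. Hence $(1-\Delta)\phi_L\to0$ in $L^2$, a
contradiction.

(2) The inequality $\|\eta\|_{L^6}\le C\|\nabla\eta\|_{L^2}$ is invariant under scaling.
The embeddings $H^1\subset L^6$ and $W^{1,6}\subset L^\infty$ have constants independent of
$L\ge1$. This proves the first estimate. The second follows from
$\|\nabla^2\eta\|_{L^2}=\|\Delta\eta\|_{L^2}$ and
$\|\nabla\eta\|_{L^2}^2\le\|\Delta\eta\|_{L^{6/5}}\|\eta\|_{L^6}$.
\end{proof}

Fix $w_0\in(0,\frac14)$ and put $f_0=1-\sn^2w_0$. For small $a>0$ we define $\kappa>1$ by
\begin{equation}\label{eq:a}
  b=\delta(2\kappa^2-1)=\frac1{f_0\,a^2}.
\end{equation}

\begin{proposition}[periodic lumps]\label{prop:lumps}
There is a constant $C$ such that, for all small $a$ and all large $L$, the system
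\eqref{eq:phi}--\eqref{eq:w} has a smooth solution on $\T_L$ of the form
\begin{equation}\label{eq:ansatz}
  \varphi=a\psi,\qquad w=w_0+a^2\eta,\qquad \Omega^2=a^2\mu\,L^{-3},
\end{equation}
where $\eta$ has mean zero, $\|\psi\|_{H^2}+\|\nabla\eta\|_{H^1}\le C$ and
$C^{-1}\le\mu\le C$.
\end{proposition}
\begin{proof}
Put $P=\sn w\,\cs w$ and $P_0=\sn w_0\,\cs w_0>0$. With \eqref{eq:a} and
\eqref{eq:ansatz} the system becomes
\begin{equation}\label{eq:system}
  -\Delta\psi+\psi-\psi^3=\mathcal E,\qquad \Delta\eta=\mathcal F-\mu L^{-3}P,
\end{equation}
where
\begin{align*}
  \mathcal E&=\psi-\psi^3-a^{-1}\mathcal U_\varphi+Ka^3\sn(a\psi)\cs(a\psi)\,|\nabla\eta|^2,\\
  \mathcal F&=\frac{P\,\sn^4(a\psi)}{2f_0\,a^4}+2Ka\,\frac{\sn(a\psi)}{\cs(a\psi)}\,\nabla\psi\cdot\nabla\eta .
\end{align*}
Write $\psi=Q_L+\phi$. Let $\mathcal B$ be the set of pairs of even functions
$(\phi,\eta)$ with
\[
  \|\phi\|_{H^2}\le r_*,\qquad \textstyle\int\eta=0,\qquad \|\nabla\eta\|_{H^1}\le R_*,
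\]
where $r_*\le1$ and $R_*$ are chosen below. On $\mathcal B$ the functions $\psi$ and
$\eta$ are bounded uniformly in $L$. In this proof the constants in $O(\cdot)$ may depend on
$R_*$, and the constants $C_1,C_2$ do not. None of them depends on $a$ or $L$.

For $(\phi,\eta)\in\mathcal B$ define $\mu=L^3\int\mathcal F\big/\!\int P$, so that the
right side of the second equation in \eqref{eq:system} has mean zero. We have
$P=P_0+O(a^2)$ and
\[
  \mathcal F=\frac{P_0}{2f_0}\,\psi^4+O(a^2)\bigl(\psi^4+|\nabla\psi||\nabla\eta|\bigr).
\]
The last bracket is bounded in $L^1\cap L^2$, since $H^1\subset L^4$. Therefore
\begin{equation}\label{eq:mu}
  \mu=\frac1{2f_0}\int\psi^4+O(a^2),\qquad
  \|\mathcal F-\mu L^{-3}P\|_{L^1\cap L^2}\le C_1+O(a^2).
\end{equation}
Next,
\[
  \mathcal U_\varphi=\sn\varphi\,\cs\varphi\,(1+K\Omega^2\sn^2w)
  -\frac{f}{f_0a^2}\,\sn^3\varphi\,\cs\varphi-\frac{f_\varphi}{4f_0a^2}\,\sn^4\varphi ,
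\]
with $f=f_0+O(a^2)$, $f_\varphi=O(a)$ and $\Omega^2=O(a^2)$. It follows that
$\mathcal E=O(a^2)\,|\psi|\,(1+|\nabla\eta|^2)$, and so $\|\mathcal E\|_{L^2}=O(a^2)$.

Define $(\phi,\eta)\mapsto(\tilde\phi,\tilde\eta)$ by
\[
  A_L\tilde\phi=\mathcal E+(\Delta Q_L-Q_L+Q_L^3)+3Q_L\phi^2+\phi^3,\qquad
  \Delta\tilde\eta=\mathcal F-\mu L^{-3}P,\qquad \textstyle\int\tilde\eta=0 .
\]
Both functions are even. By Lemma~\ref{lem:linear}, \eqref{eq:residual} and \eqref{eq:mu},
\[
  \|\tilde\phi\|_{H^2}\le C_2r_*^2+O(a^2)+o(1),\qquad
  \|\nabla\tilde\eta\|_{H^1}\le C_2+O(a^2),
\]
where $o(1)\to0$ as $L\to\infty$. Take $R_*=C_2+1$. Take $r_*$ so small that
$C_2r_*\le\frac12$ and that $\int\psi^4\ge\frac12\int Q^4$ on $\mathcal B$ for large $L$.
For small $a$ and large $L$ the map then sends $\mathcal B$ into itself, and $\mu$ is
bounded above and below by positive constants.

For fixed $L$ the convex set $\mathcal B$ is compact in $W^{1,4}\times W^{1,4}$. The map
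is continuous in this topology, because $W^{1,4}\subset C^0$ and $\mathcal E,\mathcal F$ are
at most quadratic in the gradients. Schauder's theorem gives a fixed point, which
solves \eqref{eq:system}. Its gradient is in $L^6$, so it lies in $W^{2,3}$ and hence in
$W^{1,q}$ for every finite $q$. Elliptic regularity now shows that it is smooth.
\end{proof}

\subsection{The weak limit}
\begin{theorem}[smooth counterexample]\label{thm:smooth}
Let $d\ge4$, and let $(N,g)$ contain a neighbourhood of $Z=0$ with the metric
\eqref{eq:metric}. For every $\varepsilon_0>0$ there are smooth wave maps
$u_j:\R\times\T^d\to N$, with energy at most $\varepsilon_0$ and values in
$\{|Z|<\varepsilon_0\}$, that converge weakly to
\begin{equation}\label{eq:limit}
  u(t,x)=(\varrho\,e^{i\omega t},0,0,0),\qquad \varrho>0,\quad\omega>0 .
\end{equation}
The map \eqref{eq:limit} is not a weak wave map.
\end{theorem}
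\begin{proof}
Let $d=4$, with period $2\pi$ and coordinates $(x,y)\in\T^3\times\T$. Fix $w_0$ and then
$a$ so small that the solutions of Proposition~\ref{prop:lumps} take values in the given
neighbourhood and in $\{|Z|<\varepsilon_0\}$. This also fixes $\kappa$. For positive
integers $M$ and $n$, with $n$ large, put
\[
  \epsilon=\frac{\kappa}{Mn^3},\qquad L=\frac{2\pi}{n\epsilon}=\frac{2\pi Mn^2}{\kappa},\qquad
  \Lambda=\epsilon^2L^3=\frac{(2\pi)^3M}{\kappa}.
\]
Let $v_n$, $\Omega_n$, $\mu_n$ be given by Proposition~\ref{prop:lumps} for this $L$. Set
\[
  u_n(t,x,y)=\mathcal R\Bigl(\frac{\Omega_nt}{\epsilon},\ \frac{\kappa y+\nu t}{\epsilon},\
  \frac{\kappa y-\nu t}{\epsilon}\Bigr)\,v_n\Bigl(\frac x\epsilon\Bigr).
\]
By Lemma~\ref{lem:reduction} and scaling, $u_n$ is a smooth wave map. It has period
$2\pi/n$ in each $x_j$, and $\kappa/\epsilon$ is an integer, so it is defined on
$\R\times\T^4$. Its energy satisfies
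\[
  E(u_n)\le\frac{C}{\epsilon^2L^3}\int_{\T_L}\bigl(|\nabla v_n|^2+\kappa^2\varphi^2+\Omega_n^2\bigr)\,dX
  \le\frac{C'}{\Lambda},
\]
with $C'$ independent of $n$ and $M$. Fix $M$ so large that $C'/\Lambda\le\varepsilon_0$.

The numbers $(\Omega_n/\epsilon)^2=a^2\mu_n/\Lambda$ lie in a compact subset of
$(0,\infty)$. Along a subsequence they converge to some $\omega^2>0$. The averages of
$\psi^2$ and $\eta^6$ over $\T_L$ are $O(L^{-3})$. Hence $v_n(x/\epsilon)$ converges in
measure to the point $(w,\varphi)=(w_0,0)$, where $z_1=z_2=0$. So $u_n$ converges locally in
measure, and therefore weakly, to \eqref{eq:limit} with $\varrho=\sn w_0$.

The limit is smooth and depends only on $t$, so it is a weak wave map only if it is a
geodesic. It lies in the surface $\{z_1=z_2=0,\ Z'=0\}$, where $g=g_K$, and there it is a circle of
geodesic curvature $\cs w_0/\sn w_0\ne0$.
\end{proof}

\begin{corollary}[targets near space forms]\label{cor:targets}
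Let $d\ge4$ and $m\ge6$. Weak compactness of smooth wave maps fails for
\begin{enumerate}
\item[(a)] real-analytic metrics on $S^m$ that are arbitrarily $C^\infty$-close to the round metric;
\item[(b)] metrics arbitrarily $C^\infty$-close to any given flat or hyperbolic metric on a
  closed $m$-manifold, and in particular for some closed targets of negative curvature.
\end{enumerate}
\end{corollary}
\begin{proof}
For (a), let $Z$ be the first $m$ coordinates on $S^m\subset\R^{m+1}$. The perturbation in
\eqref{eq:metric} has polynomial coefficients, so it defines a real-analytic metric on
the whole sphere for small $\delta$. For (b), multiply the perturbation by a cutoff that
is supported in a small ball and equals $1$ near its centre. In both cases let
$\delta\to0$.
\end{proof}

\section{Point sources: stress and the target metric}\label{sec:sources}
In three space dimensions there is no spare variable to carry the phases
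\eqref{eq:phases}. We therefore look for a static lump. The Pohozaev identity excludes
smooth ones of finite energy, but it does not apply in the presence of point sources.

\subsection{The stress of a point source}
For a symmetric $2$-tensor $\gamma$ on an open subset of $\R^3$ put
\[
  T(\gamma)=\tfrac12(\tr\gamma)\,I-\gamma .
\]
If $U$ is a smooth map into a manifold with metric $h$, and $\tau$ is its tension, then
differentiation gives the identity of Baird and Eells \cite{BE},
\begin{equation}\label{eq:stress}
  \dv T(U^*h)=-h(\tau,dU).
\end{equation}
For a point $p\in\R^3$ write
\[
  r=|X-p|,\qquad \nn=\frac{X-p}{r},\qquad \Theta=\nn^*g_{S^2}=r^{-2}(I-\nn\otimes\nn).
\]

\begin{lemma}[sources with an arbitrary angular pattern]\label{lem:source}
On $\R^3\setminus\{p\}$ the following hold.
\begin{enumerate}
\item For every smooth $e>0$ on $S^2$, the map $\nn$ is harmonic into $(S^2,e\,g_{S^2})$.
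\item For every smooth function $F$, $\ \dv T(F\Theta)=r^{-2}(\partial_rF)\,\nn$.
\item For every smooth function $\chi(r)$, the tensor
  $\beta=r^{-1}\chi'\,dr^2+(\chi+\frac12r\chi')\,\Theta$ satisfies $\dv T(\beta)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The map $\nn$ does not depend on $r$, and on each sphere $r=\mathrm{const}$ it is a
conformal map of surfaces, hence harmonic. This is (1). Statement (2) follows from
$T(F\Theta)=Fr^{-2}\,\nn\otimes\nn$ and
$\dv(\lambda\,\nn\otimes\nn)=r^{-2}\partial_r(r^2\lambda)\,\nn$. For (3), a radial function
$A$ gives $\dv T(A\,dr^2)=-(\frac12A'+2A/r)\,\nn$. For $A=\chi'/r$ this equals
$-r^{-2}(\frac32\chi'+\frac12r\chi'')\,\nn$, and by (2) the second term of $\beta$ cancels it.
\end{proof}

In words: for $F\ge0$ the stress $T(F\Theta)$ is that of a bundle of straight cables under
tension, all fastened at $p$. Part (1) says that the source may hold any such bundle.

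\subsection{Balancing a force with four sources}
Fix a tetrahedron with vertices $p_1,\dots,p_4$ whose interior contains $\bar B_2$, and a
number $R$ with $|p_i|\le R-4$. Let $r_i,\nn_i,\Theta_i$ refer to $p_i$, and let
$\mathcal K_i$ be the convex hull of $p_i$ and $\bar B_2$. Choose $r_0\in(0,\frac13)$ so small that the closed
balls $\{r_i\le3r_0\}$ are disjoint and that the $i$-th ball misses $\mathcal K_l$ for
$l\ne i$. Fix a smooth function $\chi(r)$ with values in $[0,1]$, equal to $1$ for $r\le2r_0$ and to $0$ for
$r\ge3r_0$. Put $D=\bar B_R\setminus\{p_1,\dots,p_4\}$.

\begin{lemma}[a conserved stress]\label{lem:balance}
Let $H_n:\bar B_R\to\R^4$ be smooth maps, harmonic for $|X|>1$, that converge in
$C^\infty$ to an immersion $H_\infty$. For all large $n$, including $n=\infty$, there are
Riemannian metrics $\gamma_n$ on $D$ and smooth positive functions $e_{i,n}$ on $S^2$ such
that $\dv T(\gamma_n)=0$ and
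\[
  \gamma_n=H_n^*g_E\quad\text{for }|X|\ge R-2,\qquad
  \gamma_n=H_n^*g_E+e_{i,n}(\nn_i)\,\Theta_i\quad\text{for }r_i\le2r_0 .
\]
Moreover $\gamma_n\to\gamma_\infty$ in $C^\infty_{\rm loc}(D)$ and $e_{i,n}\to e_{i,\infty}$ in $C^\infty$.
\end{lemma}
\begin{proof}
We omit the index $n$. By \eqref{eq:stress} the vector field
$\mathbf f=\dv T(H^*g_E)$ is supported in $\bar B_1$. Let $\lambda_i$ be the barycentric
coordinates of the tetrahedron. They are positive on $\bar B_2$, and from
$\sum\lambda_i=1$, $\sum\lambda_ip_i=X$ we get
\[
  \sum_i\lambda_i\,(X-p_i)=0,\qquad \sum_i(\mathbf f\cdot\nabla\lambda_i)\,(X-p_i)=-\mathbf f .
\]
Take $\chi_0\in C_c^\infty(B_2)$ with $\chi_0\ge0$ and $\chi_0=1$ on $\bar B_1$. For a
large constant $A$, independent of $n$, the functions
\[
  q_i=r_i\,\bigl(A\chi_0\lambda_i-\mathbf f\cdot\nabla\lambda_i\bigr)\in C_c^\infty(B_2)
\]
are nonnegative, and $\sum_iq_i\nn_i=\mathbf f$. Define
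\[
  F_i(p_i+r\nn)=\int_r^\infty q_i(p_i+s\nn)\,s^2\,ds\ \ge0 .
\]
This function is smooth away from $p_i$, vanishes outside $\mathcal K_i$, and is independent of $r$ for
$r\le3r_0$. By Lemma~\ref{lem:source}(2), $\dv T(F_i\Theta_i)=-q_i\nn_i$. Let $\beta_i$ be the
tensor of Lemma~\ref{lem:source}(3) for $p_i$ and $\chi$, and put
\[
  \gamma=H^*g_E+\sum_iF_i\Theta_i+c\sum_i\beta_i .
\]
Then $\dv T(\gamma)=\mathbf f-\mathbf f=0$. The tensor $\beta_i$ equals $\Theta_i\ge0$ for
$r_i\le2r_0$, is bounded for $2r_0\le r_i\le3r_0$, and vanishes elsewhere. Since $H^*g_E$ is
positive definite uniformly for large $n$, so is $\gamma$ if the constant $c>0$ is small enough. The
stated forms of $\gamma$ hold with $e_i=F_i+c$. The convergence follows from the formulas.
\end{proof}

\subsection{The target metric}
Fix a smooth function $\phi$ on $\R^3$ with $\phi=1/|X|$ for $|X|\ge1$ and $\phi\ge1$ on $B_1$.
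Given harmonic functions $\rho_n$, define maps into $\R^7=\{(w,Y,v)\in\R\times\R^3\times\R^3\}$ by
\begin{equation}\label{eq:U}
  U_n=(H_n,V),\qquad H_n=\bigl(\phi+\rho_n,\ \phi^3X-\nabla\rho_n\bigr),\qquad
  V=\sum_i\chi(r_i)\,\nn_i .
\end{equation}
For $|X|\ge1$ we have $H_n=(G_n,-\nabla G_n)$ with $G_n=|X|^{-1}+\rho_n$, so $H_n$ is harmonic
there. The first component is the Coulomb tail. The component $Y$ serves to make $H_n$ an embedding.

\begin{proposition}[the lump is harmonic]\label{prop:target}
Suppose $\rho_n\to0$ in $C^\infty(\bar B_R)$. For large $n$ there are smooth metrics $h_n$ on
$\R^7$ with the following properties.
\begin{enumerate}
\item $U_n:D\to(\R^7,h_n)$ is harmonic.
\item All $h_n$ are Euclidean outside a fixed compact subset of $\{w>\frac1R+\frac1{4R^2}\}$.
\item $h_n$ converges in $C^\infty$ to a Riemannian metric $h_\infty$.
\end{enumerate}
\end{proposition}
\begin{proof}
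We include the case $n=\infty$, with $\rho_\infty=0$. Put $s_0=1/(2R^2)$ and define
\[
  \Phi_n(\xi,s)=\bigl(\phi(\xi)+s+\rho_n(\xi),\ (\phi(\xi)+s)^3\xi-\nabla\rho_n(\xi)\bigr),
  \qquad \xi\in\bar B_R,\quad|s|\le s_0 .
\]
The map $\Phi_\infty$ is an embedding into $\R^4$, with inverse $\xi=Y/w^3$, $s=w-\phi(\xi)$. Since
$\Phi_n\to\Phi_\infty$ in $C^\infty$, the map $\Phi_n$ is an embedding for large $n$. We use
$(\xi,s,v)$ as coordinates. In them $U_n$ is the graph $X\mapsto(X,0,V(X))$. As
$H_n=\Phi_n(\cdot,0)$, Lemma~\ref{lem:balance} applies. We again omit the index $n$.

\emph{The tangential equation.} Let $k_i$ be a metric on $\R^3$ that equals
$d|v|^2+e_i(v/|v|)\,g_{S^2}$ for $\frac12\le|v|\le2$; we obtain it by patching with $|dv|^2$
by a fixed cutoff. Consider the metrics
\[
  h^{\rm out}=\Phi^*g_E+|dv|^2,\qquad h^i=\Phi^*g_E+k_i,\qquad
  h^{\rm mid}=\gamma(\xi)+ds^2+|d(v-V(\xi))|^2 ,
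\]
the last one for $\xi\in D$. Their pull-backs by $U$ equal $\gamma$ for $|X|\ge R-2$, for
$0<r_i\le2r_0$, and on all of $D$, respectively. The map $U$ is harmonic for $h^{\rm out}$ in the
first region, where $U=(H,0)$. It is harmonic for $h^i$ in the second region: there $h^i$ is a product, $H$ is harmonic, the
sphere $|v|=1$ is totally geodesic for $k_i$, and Lemma~\ref{lem:source}(1) applies.

Combine these metrics by a fixed partition of unity in $\xi$, subordinate to their regions.
We obtain a smooth metric $h'$ with $U^*h'=\gamma$, which equals $h^i$ for $|\xi-p_i|\le r_0$ and
$h^{\rm out}$ for $|\xi|\ge R-\frac32$. Let $\tau$ be the tension of $U$ for $h'$. It vanishes on these five
sets. By \eqref{eq:stress} and $\dv T(\gamma)=0$, the covector $\tau^\flat=h'(\tau,\cdot)$
annihilates the tangent spaces of the graph.

\emph{The normal equation.} Put
\[
  \ell(\xi,s,v)=\frac{\tau^\flat(\xi)\bigl(0,\,s,\,v-V(\xi)\bigr)}{\tr\gamma(\xi)} ,
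\]
extended by zero to $\xi=p_i$. This function is smooth and vanishes on the graph. Since $\tau^\flat$ annihilates
tangent vectors, $d\ell=\tau^\flat/\tr\gamma$ along the graph. By the formula for the
connection of a conformal metric, the tension of $U$ for $h''=e^{2\ell}h'$ is
\[
  \tau+2\sum_jd\ell(\partial_jU)\,\partial_jU-(\tr\gamma)\operatorname{grad}_{h'}\ell=\tau-\tau=0 .
\]

\emph{Extension.} Let $\vartheta(s,v)$ be a fixed cutoff with values in $[0,1]$, equal to $1$ near
$\{s=0,\ |v|\le1\}$ and supported in $\{|s|<s_0,\ |v|<3\}$. The metric
$\vartheta h''+(1-\vartheta)h^{\rm out}$ agrees with $h''$ near the graph. It agrees with $h^{\rm out}$
outside a fixed compact subset of $B_{R-1}\times(-s_0,s_0)\times B_3$. Transport it to $\R^7$ by
$\Phi\times\mathrm{id}$ and extend it by $g_E$. This is $h_n$, and (1) holds. Where it is not
Euclidean,
\[
  w\ge\frac1{R-1}-s_0-o(1)\ge\frac1R+\frac1{2R^2}-o(1),
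\]
which gives (2). All cutoffs are independent of $n$, and $\Phi_n$, $\gamma_n$, $e_{i,n}$ converge
with all derivatives on the compact sets where they are used. This gives (3).
\end{proof}

\section{Point sources: weak solutions in three space dimensions}\label{sec:weak}
\subsection{Two planes of lumps}
In this section $\T^3=(\R/2\Z)^3$, $x=(x_1,x')$ and $\mathbf e_1=(1,0,0)$. Put
\[
  \Gamma(x)=\sum_{k\in\Z^2\setminus\{0\}}\frac1{|k|}\,e^{-2\pi|k||x_1|}\,e^{2\pi ik\cdot x'} .
\]
Comparing Fourier coefficients in $x'$ gives
$-\Delta(\Gamma-2\pi|x_1|)=4\pi\sum_{k\in\Z^2}\delta_{(0,k)}$. Hence
\[
  \mathcal G=\Gamma-2\pi|x_1|-|x|^{-1}
\]
is harmonic near the column $\R\times[-\frac12,\frac12]^2$. Since $\Gamma$ and its derivatives decay
exponentially as $|x_1|\to\infty$, the function $\mathcal G+2\pi|x_1|$ and all derivatives of
$\mathcal G$ of positive order are bounded on the column.

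Let $W$ be the $2$-periodic function equal to $-2\pi|x_1|$ on $[-1,1]$. For a positive integer $n$ put
\[
  w_n(x)=W(x_1)+\frac1n\sum_{l\in\Z}(-1)^l\,\Gamma\bigl(n(x-l\mathbf e_1)\bigr).
\]
This function is harmonic outside the lattice $\Z\times(n^{-1}\Z)^2$, has period $1/n$ in $x_2$
and $x_3$, and satisfies $w_n(x+\mathbf e_1)=-2\pi-w_n(x)$. In the variable $X=n^2x$ consider
the cell
\[
  \mathcal C_n=\{|X_1|\le n^2/2,\ |X_2|,|X_3|\le n/2\}.
\]
On it $w_n(X/n^2)=|X|^{-1}+\rho_n(X)$, where $\rho_n$ is harmonic. It differs from
$n^{-1}\mathcal G(X/n)$ by the terms with $l\ne0$, which are exponentially small in $n$ together
with their derivatives. Therefore, on $\mathcal C_n$,
\begin{equation}\label{eq:rho}
  \bigl|\rho_n+2\pi n^{-2}|X_1|\bigr|\le Cn^{-1},\qquad
  |\nabla^k\rho_n|\le C_kn^{-k-1}\quad(k\ge1).
\end{equation}
In partic, $\rho_n\to0$ in $C^\infty(\bar B_R)$. Define $U_n$ on $\mathcal C_n$ by \eqref{eq:U}
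and put $u_n(x)=U_n(n^2x)$. Extend $u_n$ with period $1/n$ in $x_2$ and $x_3$, and by
\[
  u_n(x+\mathbf e_1)=\iota\,u_n(x),\qquad \iota(w,Y,v)=(-2\pi-w,-Y,v).
\]
At distance more than $R/n^2$ from the lattice we have $u_n=(w_n,-n^{-2}\nabla w_n,0)$, so the
extension is smooth across the faces of the cells. Let $h_n$ be the metrics of
Proposition~\ref{prop:target}. On $\{w<-\pi\}$ replace $h_n$ by $\iota^*h_n$, and keep the name
$h_n$; do the same for $h_\infty$. Then $\iota$ is an isometry of each of these metrics, and all
of them are Euclidean on the slab
\[
  \mathcal S=\{-2\pi-\tfrac1R-\tfrac1{4R^2}<w<\tfrac1R+\tfrac1{4R^2}\}.
\]

\begin{proposition}[the array]\label{prop:array}
For large $n$ the map $u_n:\T^3\to(\R^7,h_n)$ is weakly harmonic and smooth outside a finite set.
The sequence $u_n$ is bounded in $L^\infty\cap H^1$ and converges almost everywhere to
$(W(x_1),0,0)$.
\end{proposition}
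\begin{proof}
By \eqref{eq:rho}, on $\mathcal C_n\setminus B_R$ the first component of $U_n$ lies between
$-\pi-C/n$ and $1/R+C/n$. So $U_n$ takes values in $\mathcal S$ there, and it is harmonic because its components are
harmonic functions. On $D$ its first component is positive, and it is harmonic by
Proposition~\ref{prop:target}. By periodicity and the isometry $\iota$, the map $u_n$ is smooth and
harmonic away from four points in each cell.

Since $|\nabla V|\le C\sum_ir_i^{-1}$, the energy of $U_n$ on $B_R$ is bounded. The cell has volume
$n^4$, so by \eqref{eq:rho}
\[
  \int_{\mathcal C_n\setminus B_R}|\nabla U_n|^2\,dX
  \le C\int_{\mathcal C_n\setminus B_R}\bigl(|X|^{-4}+n^{-4}\bigr)\,dX\le C .
\]
In the variable $x$ each cell therefore has energy at most $Cn^{-2}$, and $\T^3$ consists of $8n^2$
cells. The bound in $L^\infty$ also follows from \eqref{eq:rho}.

The singular points are removable for the weak equation. Indeed, multiply a test field by a
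cutoff that vanishes on balls of radius $\varepsilon$ about them and equals $1$ outside the doubled balls. The gradient of the
cutoff has $L^2$ norm $O(\varepsilon^{1/2})$, so we may let $\varepsilon\to0$.
Finally, if $x_1\notin\Z$, then $w_n(x)\to W(x_1)$ and $n^{-2}\nabla w_n(x)\to0$.
\end{proof}

\subsection{A single target}
The metrics $h_n$ still depend on $n$. Since they converge smoothly, a subsequence of them can be
placed on totally geodesic slices of one manifold.

\begin{theorem}[counterexample in every dimension $d\ge3$]\label{thm:weak}
Every closed manifold $N$ of dimension at least $8$ has a smooth Riemannian metric with the
following property. There are weakly harmonic maps $\hat u_j:\T^3\to N$, each smooth outside a finite
set, that converge weakly in $H^1$ to a Lipschitz map $\hat u$ which is not weakly harmonic.

For every $d\ge3$ the $\hat u_j$, regarded as maps on $\R\times\T^d$, are weak wave maps of bounded energy
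that conserve energy locally. Their weak limit is not a weak wave map.
\end{theorem}
\begin{proof}
Choose $n_j\to\infty$ such that $\|h_{n_j}-h_\infty\|_{C^j}\le2^{-j^2}$. Take
$\vartheta\in C_c^\infty(\frac34,\frac54)$ with $0\le\vartheta\le1$ and $\vartheta=1$ near $1$. On
$\R^8=\R^7\times\R_\sigma$ put
\[
  g=d\sigma^2+h_\infty+\sum_{j\ge1}\vartheta(2^j\sigma)\,(h_{n_j}-h_\infty).
\]
For $j\ge k$ the $j$-th term has $C^k$ norm at most $C_k2^{jk-j^2}$, so $g$ is smooth. The terms have
disjoint supports, so at each point $g-d\sigma^2$ is a convex combination of two metrics on $\R^7$.
Hence $g$ is a Riemannian metric.

Near $\sigma=2^{-j}$ it is the product $d\sigma^2+h_{n_j}$. By Proposition~\ref{prop:array} the maps
$\hat u_j=(u_{n_j},2^{-j})$ are weakly harmonic for $g$, and they converge weakly in $H^1$ to
$\hat u=(W(x_1),0,0,0)$. The limit takes values in $\mathcal S\times\R$, where $g$ is Euclidean. It is not
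weakly harmonic, since
\[
  \Delta W=-4\pi\,\delta_{\{x_1=0\}}+4\pi\,\delta_{\{x_1=1\}}\ne0 .
\]

All these maps take values in a fixed ball of $\R^8$. If $\dim N=m\ge8$, take the product of $g$ with the
Euclidean metric of $\R^{m-8}$. Identify a larger ball of $\R^m$ with a chart of $N$, and
extend the metric to $N$ without changing it near the images.

A map that is independent of $t,x_4,\dots,x_d$ is a weak wave map exactly when it is weakly harmonic. Its
energy density does not depend on $t$ and its energy flux is zero, so energy is conserved locally.
\end{proof}

\begin{corollary}[no bound on second derivatives]\label{cor:W21}
The maps of Theorem~\ref{thm:weak} satisfy $\|\nabla^2\hat u_j\|_{L^1(B)}\to\infty$ for every
ball $B$ centred on the plane $x_1=0$, although their energies are bounded.
\end{corollary}
\begin{proof}
Let $n=n_j$. On $\{R<|X|<n/2\}\subset\mathcal C_n$ the map takes values where $g$ is Euclidean. There
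$|\nabla^2\hat u_j|\ge|\nabla^2w_n|$, since the covariant Hessian is the tangential part of the
ambient one. By \eqref{eq:rho},
\[
  \int_{R<|X|<n/2}\bigl|\nabla^2(|X|^{-1}+\rho_n)\bigr|\,dX\ge c\ln n-C .
\]
In the variable $x$ this integral is multiplied by $n^{-2}$, and $B$ contains at least $c_Bn^2$
disjoint translates of this region.
\end{proof}

\begin{remark}
Corollary~\ref{cor:W21} disproves the estimate conjectured in \cite{Ri07} in the class of all weakly
harmonic maps. It says nothing about smooth or stationary harmonic maps. Our maps are not stationary,
because the cables of Lemma~\ref{lem:balance} exert a net force on each source.
\end{remark}

\section{Status of the statements and open problems}
\paragraph{Status.} Apart from standard facts (Sobolev inequalities, elliptic regularity,
Schauder's theorem), the proofs use one quoted result, the decay and nondegeneracy of $Q$. It is needed
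only for the smooth examples. Together with \cite{FMS1,FMS2}, Theorem~\ref{thm:weak} shows that
$d=2$ is the largest dimension in which weak compactness holds for all closed targets.

\paragraph{Open.}
\begin{enumerate}
\item Smooth wave maps with $d=3$. Theorem~\ref{thm:smooth} needs a fourth space variable, and the maps of
  Theorem~\ref{thm:weak} are singular.
\item Targets of lower dimension, in particular surfaces, and real-analytic targets in
  Theorem~\ref{thm:weak}.
\item Generic targets. Both of our metrics are special.
\item Existence of global weak wave maps for all finite-energy data and general targets when $d\ge3$.
  Our examples show that an energy bound alone does not allow one to pass to the limit. They do not
  show that weak solutions fail to exist.
\end{enumerate}

\section{Conclusion}
For wave maps in three or more space dimensions, weak compactness depends on the target.
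Small lumps can carry a charge proportional to their energy, and an array of them leaves a source
in the limit. In four dimensions two nearly characteristic phases bind such lumps smoothly, for targets
arbitrarily close to the round sphere. In three dimensions four point sources support a static lump,
and the same example shows that weakly harmonic maps are not closed under weak convergence.

\end{document}
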